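# Interpolating a manifold through given points

Claude

*Autonomous unpublished manuscript*

**Abstract.** Whitney's extension problem asks whether given data lie on the graph of a smooth function. We treat the version without preferred coordinates: does a set $E\subset\mathbb R^n$, with no density assumption, lie on a $d$-dimensional $C^m$ submanifold, and how regular can that submanifold be? For compact $E$ we give a necessary and sufficient condition. For finite $E$ and $m\ge2$, let $\tau(E)$ be the largest scale at which a submanifold through $E$ can have bounded $C^m$ geometry around every data point. For all $1\le d<n$ we determine the complexity of computing $\tau(E)$ to within a constant factor.

1. If $d\le3$, or if $d=4$ and $n\ge7$, this can be done in polynomial time.
2. In every other case it is NP-hard, whatever the constant.

We also show that $\tau$ obeys a finiteness principle if and only if $d\le2$.

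## 1. Introduction

Given a set of points, one would like to know whether a smooth manifold of prescribed dimension passes through it. If the manifold must be a graph over a fixed coordinate plane, this is Whitney's extension problem [21], which is now well understood. Fefferman characterized the functions on a compact set that have a $C^m$ extension [9]. He also proved a finiteness principle [8]: on a finite set, the least norm of an interpolant is forced, up to a constant factor, by a subset of bounded size. Fefferman and Klartag [14] compute this norm up to a constant factor in nearly linear time. The subject is surveyed in [10].

The corresponding problem for submanifolds is called the geometric Whitney problem by Fefferman, Ivanov, Kurylev, Lassas and Narayanan [11]. They solve it, in an approximate form, for sets that fill out the manifold. The fitting algorithms of [12, 13] also use dense samples. In these settings the data determine the tangent planes. For arbitrary compact sets and $m=1$, Bonatti and Crovisier [3] give a criterion in terms of plane fields. Fefferman, Mitter and Narayanan [15] test whether a probability distribution is close in mean square to a manifold of given volume and reach. Their algorithm searches exponentially many configurations, and they do not consider exact interpolation.

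To our knowledge the following questions have remained open for general sets. This paper answers them.

- *The qualitative question.* Which compact sets lie on a $d$-dimensional $C^m$ submanifold?
- *The algorithmic question.* Can the best regularity of a submanifold through a finite set be computed efficiently, up to a constant factor?
- *The finiteness question.* Is that regularity determined by subsets of bounded size?

Our main tool is the central construction of [15]. There, local squared-distance functions are averaged by a partition of unity. A manifold is then recovered as the set where the gradient of the average is orthogonal to the top eigenspace of its Hessian. This separates the search for a manifold into a choice of compatible planes and a convex problem on jets. We use the first-order form of the construction found in [12], and apply it to functions that vanish on $E$. The resulting manifold contains $E$ exactly, and no derivatives are lost.

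It remains to choose the planes. By convex programming we compute at each data point the Hessian of a sum of squares vanishing on $E$. Its large eigenvalues mark the possible normal directions. Where the data are sparse there may be $r>n-d$ of them, and a subspace must be selected. At such a place, however, the data are at most $(n-r)$-dimensional. The balance between these two numbers decides which obstructions can occur. They are absent for $d\le2$ and linear in the other tractable cases. In the remaining cases they can encode NP-hard problems.

We also borrow the Pontryagin–Thom construction [20], the Federer–Fleming projection [7], and the rounding of cochains used in quantitative topology [6]. One reduction adapts an argument of Arora, Babai, Stern and Sweedyk [1]. Earlier hardness results for extensions of maps and for optimal Lipschitz constants appear in [5] and [4].

### 1.1. Definitions

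Fix integers $1\le d<n$ and $m\ge1$, and put $q=n-d$. A *manifold* is an embedded $d$-dimensional $C^m$ submanifold of $\mathbb R^n$ without boundary. It need not be compact or connected. We identify a linear subspace with the orthogonal projection onto it, and write $Gr(k,n)$ for the set of $k$-planes in $\mathbb R^n$. Matrices carry the operator norm, and functions carry the norm $\|f\|=\max_{|\alpha|\le m}\sup|\partial^\alpha f|$.

**Definition 1 (Normal vectors).** Let $I(E)$ be the space of $C^m$ functions on $\mathbb R^n$ that vanish on $E$. For $x\in E$, let
$$\Sigma(x)=\{\nabla f(x):f\in I(E)\},\qquad \sigma(x)=\{\nabla f(x):f\in I(E),\ \|f\|\le1\}.$$

The spaces $\Sigma(x)$ belong to the linear theory, and are obtained from $E$ by finitely many Glaeser refinements [9]. Let $Th$ be the one-point compactification of $\{(N,v):N\in Gr(q,n),\ v\in N\}$. It contains $Gr(q,n)$ as the zero section.

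**Theorem 1.** *Let $E\subset\mathbb R^n$ be compact.*

*(a) $E$ lies on a manifold if and only if there is a continuous map $N:E\to Gr(q,n)$ with $N_x\subset\Sigma(x)$ for all $x\in E$.*

*(b) $E$ lies on a compact manifold if and only if some such $N$ is null-homotopic as a map into $Th$.*

For the quantitative results, let $m\ge2$.

**Definition 2 (Patch).** A patch of radius $\tau$ centered at $x$ is a set $\{x+u+\psi(u):u\in P,\ |u|<\tau\}$. Here $P$ is a $d$-plane, and $\psi$ is a $C^m$ map into $P^\perp$ with
$$\psi(0)=0,\qquad D\psi(0)=0,\qquad \sup\|D^l\psi\|\le\tau^{1-l}\quad(2\le l\le m).$$

**Definition 3 (Interpolation radius).** $\tau(E)$ is the supremum of all $\tau$ for which some manifold coincides, in each ball $B(x,\tau)$ with $x\in E$, with a patch of radius $\tau$ centered at $x$.

Clearly $\tau(\lambda E)=\lambda\tau(E)$, and $\tau(F)\ge\tau(E)$ when $F\subset E$. For $m=2$, the number $\tau(E)$ plays the role of the best reach, with the manifold allowed to end at distance $\tau$ from the data.

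**Theorem 2.** *Fix $m\ge2$ and $1\le d<n$. Consider the problem of computing $\tau(E)$ to within a factor $C$, given a finite set $E\subset\mathbb Q^n$.*

*(a) If $d\le3$, or if $d=4$ and $n\ge7$, it is solvable in polynomial time for some $C=C(m,n)$.*

*(b) If $d\ge5$, or if $d=4$ and $n\in\{5,6\}$, it is NP-hard for every $C$.*

**Theorem 3.** *Let $m\ge2$. If $d\le2$, there are $k^\#$ and $c>0$, depending only on $m,n$, such that every finite $E\subset\mathbb R^n$ satisfies*
$$\tau(E)\ge c\,\min\{\tau(F):F\subset E,\ \#F\le k^\#\}.$$
*If $d\ge3$, no such constants exist.*

### 1.2. A note on constants and standard tools

A constant is *controlled* if it depends only on $m$ and $n$. The letters $c,C$ denote positive controlled constants that may change from line to line, while $c(A),C(A)$ may also depend on $A$. We use three elementary facts.

**(F1)** On symmetric matrices within $1/4$ of $Gr(k,n)$, passing to the span of the top $k$ eigenvectors is a smooth retraction onto $Gr(k,n)$, with controlled derivatives. We call it the *spectral retraction*.

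**(F2)** A real Lipschitz function on a subset of Euclidean space extends with the same Lipschitz constant and supremum norm.

**(F3)** Let $y,y'$ lie in closed faces $Q,Q'$ of a cubical grid. If $Q\cap Q'\ne\emptyset$, this intersection contains a point within $|y-y'|$ of both. Otherwise $|y-y'|$ is at least the mesh. Thus Lipschitz bounds on a grid complex can be checked face by face.

## 2. A key lemma

In the following lemma, $G$ replaces the gradient of an approximate squared-distance function, and $\Pi$ replaces the top eigenspace of its Hessian.

**Lemma 4.** *Let $\Omega\supset E$ be open, and let $G:\Omega\to\mathbb R^n$ and $\Pi:\Omega\to Gr(q,n)$ be $C^m$ maps. Suppose that $G=0$ and $\|DG-\Pi\|\le1/2$ on $E$. Then*
$$Z=\{z\in\Omega:\Pi(z)G(z)=0\}$$
*contains $E$ and is a manifold near $E$.*

*Suppose also that $m\ge2$, that $\Omega$ contains the $1/A$-neighborhood of $E$, and that $G$ and $\Pi$ have $C^m$ norms at most $A$. Then $Z$ witnesses that $\tau(E)\ge c(A)$.*

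*Proof.* Fix $x\in E$ and let $N=\Pi(x)$. When $\|\Pi(z)-N\|<1$, the projection $N$ is injective on the range of $\Pi(z)$. So near $x$ the set $Z$ is the zero set of the $N$-valued map $\Psi=N\Pi G$.

Since $G(x)=0$, we have $D\Psi(x)=N\,DG(x)$. Its restriction to $N$ is within $1/2$ of the identity, so $D\Psi(x)$ has a right inverse of norm at most $2$. By the implicit function theorem, $Z$ is near $x$ the graph of a $C^m$ map $\psi$ over $\ker D\Psi(x)$, with $\psi(0)=0$ and $D\psi(0)=0$.

Under the additional hypotheses, this holds on a ball of radius $c(A)$, and the derivatives of $\psi$ up to order $m$ are at most $C(A)$. Decreasing the radius to another $c(A)$ gives a patch. ∎

## 3. Proof of Theorem 1

**Part (a).** If $E$ lies on a manifold $M$, put $N_x=(T_xM)^\perp$. Local defining functions of $M$, multiplied by cutoffs, show that $N_x\subset\Sigma(x)$.

Conversely, let $N$ be given. The rows of the matrix $N_x$ lie in $\Sigma(x)$, so there is $G_x\in I(E)^n$ with $DG_x(x)=N_x$. For $y\in E$ near $x$ we have $\|DG_x(y)-N_y\|\le1/4$. Take a finite smooth partition of unity near $E$, subordinate to such neighborhoods, and set $G=\sum\theta_iG_{x_i}$.

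Every $G_{x_i}$ vanishes on $E$, so on $E$ we have $DG=\sum\theta_iDG_{x_i}$. Hence $\|DG-N\|\le1/4$ there. Extend $N$ continuously, smooth it, and apply (F1). This gives a smooth $\Pi$ near $E$ with $\|\Pi-N\|\le1/4$ on $E$. Now apply Lemma 4. Note that $\Pi|_E$ is homotopic to $N$, by (F1).

**Part (b).** Suppose $E\subset M$ with $M$ compact. Carry out the construction above for the set $M$ and its normal field. The zero set of $\Pi G$ is a manifold near $M$ and contains $M$, so it equals $M$ in some open set $U\supset M$.

Take a continuous $\chi\ge0$, compactly supported in $U$ and equal to $1$ on $M$. Send $z$ to $(\Pi(z),\Pi(z)G(z)/\chi(z))$ where $\chi(z)>0$, and to $\infty$ elsewhere. This is a continuous map $\mathbb R^n\to Th$ extending $\Pi|_E$. Hence $N|_E$ is null-homotopic.

Conversely, suppose $N$ is null-homotopic in $Th$. Near $E$, define $\Theta=(\Pi,\Pi G)$. By the proof of Lemma 4, it is transverse to the zero section near $E$.

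The space $Th$ is a connected finite CW complex, hence an absolute neighborhood retract. Therefore $\Theta$ is homotopic to the constant $\infty$ on some compact neighborhood $W$ of $E$. Borsuk's homotopy extension theorem gives a continuous map $\mathbb R^n\to Th$ that equals $\Theta$ on $W$ and $\infty$ outside a ball.

By relative smoothing and transversality, we may change this map outside a neighborhood of $E$ so that it is $C^m$ near the preimage of the zero section and transverse to that section. The preimage is a compact manifold containing $E$. ∎

## 4. Patching local defining functions together

From now on $E$ is finite and $m\ge2$. The next two lemmas are the quantitative form of Theorem 1(a).

**Lemma 5.** *If $\tau(E)>1$, there is $N:E\to Gr(q,n)$ such that*
$$\|N_x-N_y\|\le C|x-y|,\qquad |N_x(y-x)|\le|x-y|^2\qquad(x,y\in E),$$
*and every unit vector of $N_x$ lies in $C_1\sigma(x)$, for a controlled constant $C_1$.*

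*Proof.* Take a manifold with patches of radius $1$. Let $P,\psi$ describe the patch at $x$, and put $N_x=P^\perp$. The two inequalities are trivial if $|x-y|\ge1$. Otherwise $y=x+u+\psi(u)$ with $|u|\le|x-y|$, and they follow from $\|D\psi(u)\|\le|u|$ and $|\psi(u)|\le|u|^2$.

Fix a cutoff $\chi$ supported in $B(0,1/2)$ with $\chi(0)=1$. For a unit vector $\nu\in N_x$, the function
$$f(z)=\chi(z-x)\,\langle\nu,\ z-x-\psi(P(z-x))\rangle$$
belongs to $I(E)$, has controlled norm, and satisfies $\nabla f(x)=\nu$. ∎

**Lemma 6.** *Let $A\ge1$ and $N:E\to Gr(q,n)$. Suppose that:*

1. *$\|N_x-N_y\|\le1/16$ whenever $|x-y|\le1/A$;*
2. *for each $x\in E$ there is $G_x\in I(E)^n$ with $\|G_x\|\le A$ and $\|DG_x(x)-N_x\|\le1/8$.*

*Then $\tau(E)\ge c(A)$. This is witnessed by a manifold whose tangent vectors $v$ at each $x\in E$ satisfy $|N_xv|\le|v|/2$.*

*Proof.* Let $\rho=c/A$ with $c$ small, and let $\Omega$ be the $\rho$-neighborhood of $E$. Take a partition of unity $\{\theta_i\}$ on $\mathbb R^n$ with bounded overlap, supports of diameter at most $\rho$, and $|\partial^\alpha\theta_i|\le C\rho^{-|\alpha|}$. For each support meeting $\Omega$, choose $x_i\in E$ within $2\rho$ of all its points. On $\Omega$, define
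$$G=\sum\theta_iG_{x_i},\qquad T=\sum\theta_iN_{x_i}.$$

On $B(x,\rho)$ we have $\|T-N_x\|\le1/16$. So the spectral retraction $\Pi$ of $T$ satisfies $\|\Pi-N_x\|\le1/8$ there. At $x\in E$ the terms containing $D\theta_i$ vanish, and therefore
$$\|DG(x)-N_x\|\le CA\rho+\tfrac18+\tfrac1{16}\le\tfrac14 .$$
The $C^m$ norms of $G$ and $\Pi$ are at most $C(A)$, so Lemma 4 applies. Finally, the tangent space at $x$ is the kernel of $\Pi(x)DG(x)$, and this matrix is within $3/8$ of $N_x$. ∎

## 5. Overview of the algorithm

Sections 6–9 prove Theorem 2(a). We design a test that accepts whenever $\tau(E)>1$, and accepts only if $\tau(E)\ge c$. It has three phases.

1. Compute a field of symmetric matrices on a fine cubical complex around $E$. Its top eigenspaces describe the possible normal directions.
2. Discard the faces whose dimension exceeds the local dimension of the data.
3. Decide whether a $q$-plane can be selected in these eigenspaces, with a controlled Lipschitz constant, over the remaining complex.

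We then run the test at all relevant dyadic scales.

## 6. Constructing a field of Hessians

### 6.1. Convex programs

We use Whitney's theorem [21] for finite sets. Let $p_x$, $x\in E$, be polynomials of degree less than $m$ such that
$$|\partial^\alpha p_x(x)|\le B,\qquad|\partial^\alpha(p_x-p_y)(y)|\le B|x-y|_\infty^{m-|\alpha|}\qquad(|\alpha|<m).\tag{1}$$
Then the $p_x$ are the Taylor polynomials of a function with $\|f\|\le CB$. Conversely, the Taylor polynomials of any $f$ satisfy (1) with $B=C\|f\|$.

The conditions (1) and $p_x(x)=0$ define a polytope. Let $\sigma'(x)$ be its image under $(p_y)_{y\in E}\mapsto\nabla p_x(x)$. For a suitable controlled integer $B$,
$$C_1\sigma(x)\subset\sigma'(x)\subset C\sigma(x).$$
Since $m\ge2$, the Hausdorff distance between $\sigma'(x)$ and $\sigma'(y)$ is at most $C|x-y|$.

Let $\kappa=10^{-3}$. Fix a finite set $U$ of rational vectors in the unit ball that comes within $\kappa$ of every unit vector. Let $w_u(x)$ be the point of $\sigma'(x)$ nearest to $u$, and set
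$$H_x=\sum_{u\in U}w_u(x)w_u(x)^T.$$
If $f_u\in I(E)$ has gradient $w_u(x)$ at $x$, then $H_x$ is the Hessian of $\frac12\sum f_u^2$ at $x$. It has the following properties.

**(H1)** $0\preceq H_x\preceq C$ and $\|H_x-H_y\|\le C|x-y|^{1/2}$.

**(H2)** $H_xv\in C\sigma(x)$ whenever $|v|\le1$.

**(H3)** Each unit vector $\nu\in C_1\sigma(x)$ is within $\kappa$ of a vector $w$ with $ww^T\preceq H_x$.

For (H1), write $w=w_u(x)$ and $w'=w_u(y)$. Both have length at most $1$. The nearest-point property gives $\langle u-w,w'-w\rangle\le C|x-y|$ and $\langle u-w',w-w'\rangle\le C|x-y|$. Adding these yields $|w-w'|^2\le C|x-y|$.

Property (H2) holds because $\sigma(x)$ is convex and symmetric. For (H3), take $u\in U$ within $\kappa$ of $\nu$. Nearest-point projection fixes $\nu$ and is $1$-Lipschitz, so $w=w_u(x)$ works.

### 6.2. Eigenbundles on a grid

Let $\delta$ be the reciprocal of a large controlled integer. We write $o(1)$ for quantities that tend to $0$ with $\delta$, uniformly in $E$. Constants $C$ in this subsection, and in the construction of $\phi$ in Section 7, do not depend on $\delta$.

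Let $X$ be the complex formed by the closed cubes of the grid $\delta\mathbb Z^n$ that come within $1000\delta$ of $E$. At each vertex take $H_x$ for a nearest $x\in E$, and round its entries to multiples of $\delta$. Extend multilinearly to obtain a field $H$ on $X$. By (H1),
$$\|H(z)-H_x\|=o(1)\qquad(z\in X,\ x\in E,\ |z-x|\le C\delta).\tag{2}$$

Let $\mu_1\ge\dots\ge\mu_n$ be the eigenvalues of $H$, and put $\mu_0=\infty$ and $\mu_{n+1}=0$. Let $\gamma=\kappa^2/(2n+1)$. For $0\le r\le n$, let $X_r$ be the subcomplex of faces throughout which
$$\mu_{r+1}\le\kappa^2,\qquad\mu_r-\mu_{r+1}\ge\gamma.$$
Define $X'_r\supset X_r$ in the same way, with $2\kappa^2$ and $\gamma/2$. On $X'_r$, the top $r$ eigenvectors span a bundle $V_r$ that is smooth on each face. These bundles are nested wherever two of them are defined.

Every face $Q$ lies in some $X_r$. Indeed, at one point of $Q$ take the largest $r$ with $\mu_r-\mu_{r+1}\ge2\gamma$. Then $\mu_{r+1}\le2n\gamma$ there, and $H$ varies by $o(1)$ on $Q$. Let $r(Q)$ be the least $r$ with $Q\subset X_r$. Note that $r(Q')\le r(Q)$ when $Q'\subset Q$.

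**Observation 1.** *Let $z\in X_r$ and $x\in E$ with $|z-x|\le C\delta$, and let $W$ be a subspace of $V_r(z)$. There is $G\in I(E)^n$ with $\|G\|\le C$ and $\|DG(x)-W\|=o(1)$.*

Indeed, $\mu_r(z)\ge\gamma/2$, so $W=H(z)T$ for a matrix $T$ with $\|T\|\le2/\gamma$. By (2), $\|H_xT-W\|=o(1)$. By (H2), the columns of $H_xT$ are gradients at $x$ of functions in $I(E)$ of controlled norm. Take these functions as the components of $G$.

**Definition 4 (Section).** A section over a subcomplex of $X$ is a continuous map $g$ into $Gr(q,n)$ such that $g(z)\subset V_r(z)$ whenever $z\in X_r$.

**Lemma 7.** *(a) Suppose that each $C_1\sigma(x)$ contains the unit sphere of a $q$-plane $N_x$. Then $X_r$ is empty for $r<q$.*

*(b) If $\tau(E)>1$, there is a section $g$ over $X$. It even satisfies $g\subset V_r$ on $X'_r$, and on each face it stays within $10\kappa$ of a fixed plane.*

*Proof.* Let $\chi:\mathbb R\to[0,1]$ be continuous, equal to $0$ on $(-\infty,2\kappa^2]$ and to $1$ on $[3\kappa^2,\infty)$. On $X'_r$, the range of $\chi(H)$ lies in $V_r$.

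Let $|z-x|\le C\delta$, let $\nu\in N_x$ be a unit vector, and take $w$ from (H3). Let $w'$ be the component of $w$ in the eigenspaces of $H(z)$ with eigenvalue at most $3\kappa^2$. Then
$$|w'|^4=\langle w,w'\rangle^2\le\langle H_xw',w'\rangle\le(3\kappa^2+o(1))|w'|^2.$$
Thus $|w'|\le2\kappa$, and $|\nu-\chi(H(z))\nu|\le3\kappa$. So $\chi(H(z))$ has rank at least $q$, which proves (a).

For (b), take $N$ from Lemma 5. Give each vertex the value of $N$ at a nearest data point, interpolate multilinearly, and apply (F1). The resulting field $\Pi(z)$ is within $o(1)$ of $N_x$. Let $g(z)$ be the range of $\chi(H(z))\Pi(z)$. By the estimate above, it is a $q$-plane within $10\kappa$ of $N_x$, and it depends continuously on $z$. ∎

The test rejects if some face has $r(Q)<q$. Assume from now on that none does.

## 7. Dimension reduction

Among the faces of the grid cubes that meet $E$, keep those satisfying
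$$\dim Q\le n-r(Q).\tag{3}$$
Since $r$ is monotone, they form a subcomplex $K$.

**Lemma 8.** *If there is an $A$-Lipschitz section over $K$, then $\tau(E)\ge c(A)$.*

*Proof.* We construct a $C$-Lipschitz map $\phi:E\to K$ that keeps each point in a grid cube containing it. Start with the identity and treat $k=n,n-1,\dots,1$ in turn. At the start of step $k$, the current map is $C$-Lipschitz, and its image lies in the union of $K$ and the $k$-skeleton.

Let $Q$ be a $k$-face that violates (3). The data points currently mapped into $Q$ lie within $C\delta$ of $Q$. Let $x,y$ be two of them, and apply Observation 1 with $z\in Q$ and $W=V_{r(Q)}(z)$. Taylor's theorem gives
$$0=G(y)-G(x)=W(y-x)+o(\delta).$$
So these points lie within $o(\delta)$ of an affine plane of dimension $n-r(Q)\le k-1$.

For fixed $\varepsilon>0$ and small $\delta$, they are therefore covered by $C\varepsilon^{1-k}$ sets of diameter $\varepsilon\delta$. The $\varepsilon\delta$-neighborhood of their image in $Q$ has $k$-volume at most $C\varepsilon\delta^k$. For a small controlled $\varepsilon$, some point in the middle half of $Q$ is thus at distance at least $\varepsilon\delta$ from the image. Project radially from that point onto $\partial Q$.

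Do this in every such $Q$, leaving the other faces fixed. By (F3), this step is $C$-Lipschitz on the current image. The values of $\varepsilon$ in the $n$ steps do not depend on $\delta$, so one small $\delta$ serves for all of them. Every vertex satisfies (3), so the final image lies in $K$.

Given the section $g$, put $N_x=g(\phi(x))$. This field is $CA$-Lipschitz, and Observation 1 supplies the maps $G_x$ required by Lemma 6. ∎

## 8. Finding a section

Write $s(Q)=r(Q)-q\ge0$. Then (3) reads
$$\dim Q\le d-s(Q).\tag{4}$$
The bundle $V_{r(Q)}$ is trivial over $Q$. A section over $\partial Q$ thus gives a map into $Gr(q,q+s(Q))$, and it extends over $Q$ exactly when this map is null-homotopic. The Grassmannian is connected, and it is a point when $s(Q)=0$. So extension is automatic over edges and over faces with $s(Q)=0$.

**Observation 2.** Up to translation, only a controlled number of restrictions $H|_Q$ can occur. A Lipschitz section over $\partial Q$ that extends continuously also has a Lipschitz extension. We fix one for each boundary section that arises, and on edges we allow a controlled number of homotopy classes. By induction on dimension, only a controlled number of maps on faces is ever used. Hence every section built below has a controlled Lipschitz constant, and all computations on a single face are lookups in a fixed finite table.

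### 8.1. The case $d\le2$

By (4), every face of $K$ of dimension at least $2$ has $s=0$. So a section exists, and the test accepts. Lemma 8 gives $\tau(E)\ge c$.

### 8.2. The cases $d=3$, $q\ge2$ and $d=4$, $q\ge3$

Choose a section $g_0$ over the $1$-skeleton of $K$. For a square $Q$, let $\omega(Q)\in\mathbb F_2$ be $0$ if the plane bundle $g_0$ is orientable along $\partial Q$, and $1$ otherwise. Write $\partial^*$ for the coboundary. The test accepts if and only if the linear system
$$\partial^*a=\omega,\qquad a(e)=0\ \text{ for all edges with }s(e)=0,\tag{5}$$
has a solution over $\mathbb F_2$.

Suppose $\tau(E)>1$, and take $g$ from Lemma 7. At each vertex join $g_0$ to $g$ by a path of permitted planes. Each edge now determines a loop of planes. Let $a(e)$ record whether this loop reverses orientation. The loop is trivial when $s(e)=0$. Since $g$ extends over the squares, $a$ solves (5).

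Conversely, let $a$ solve (5). Insert an orientation-reversing loop into $g_0$ on each edge with $a(e)=1$. For $q\ge2$ and $s\ge1$, the group $\pi_1Gr(q,q+s)=\mathbb Z/2$ is detected by orientability. So the modified section extends over all squares.

By (4), a face of higher dimension has $s=0$, except when $d=4$, $\dim Q=3$ and $s(Q)=1$. In that case the obstruction lies in $\pi_2(\mathbb{RP}^q)$, which vanishes because $q\ge3$. Observation 2 and Lemma 8 give $\tau(E)\ge c$.

### 8.3. The case $d=3$, $n=4$

Here $q=1$. The obstruction is an integer, and we must also control the size of the correction.

Over $X'_2$, the lines in $V_2$ form a circle bundle. It has the section $V_1$ over $X'_1\cap X'_2$. Extend this section over the $1$-skeleton of $X'_2$, and call the result $g_0$. Its winding numbers around squares form an integer $2$-cochain $\omega$ on the pair $(X'_2,\,X'_1\cap X'_2)$. All cochains in this subsection are twisted by the orientations of $V_2$.

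The test accepts if and only if, among relative $1$-cochains on this pair,

1. $\partial^*a=\omega$ has an integer solution, and
2. $\partial^*b=\omega$ has a real solution with $\|b\|_\infty\le C_2$.

Suppose $\tau(E)>1$, and take $g$ from Lemma 7. Join $g_0$ to $g$ at each vertex by a shortest arc in the circle. The winding numbers of the resulting loops over edges give a relative integer solution. It is bounded by a controlled constant, because $g$ is nearly constant on each edge and $g_0$ comes from a finite list. Let $C_2$ be that constant. Then the test accepts.

For the converse, put $K_2=K\cap X_2$ and $K_1=K_2\cap X_1$. The following lemma is proved in the appendix. It holds because the data near $K_2$ lie on a surface, where cocycles are dual to flows.

**Lemma 9.** *For every real $1$-cocycle $\xi$ on $(X'_2,\,X'_1\cap X'_2)$ there is an integer $1$-cocycle $\zeta$ on $(K_2,K_1)$ with $|\xi-\zeta|\le C$ on the edges of $K_2$.*

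If the test accepts, apply Lemma 9 to $\xi=a-b$. On $K_2$, the integer cochain $a-\zeta$ has coboundary $\omega$, vanishes on $K_1$, and is bounded by $C+C_2$. Use it to correct the winding of $g_0$ along the edges of $K_2$. The corrected section extends over the squares of $K_2$, and we set it equal to $V_1$ on $K\cap X_1$.

The remaining faces of $K$ have $s\ge2$, so by (4) they are vertices or edges. Thus the section extends over $K$. Observation 2 and Lemma 8 give $\tau(E)\ge c$.

## 9. Number of arithmetic operations

Let $L$ be the bit length of $E$. The test solves $O(\#E)$ convex quadratic programs of polynomial size. It then solves a system over $\mathbb F_2$, or a system of integer linear equations together with a linear program, each with $O(\#E)$ unknowns and constraints. All of this takes polynomial time [16, 19].

If $E$ lies in an affine $d$-plane, then $\tau(E)=\infty$. Otherwise
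$$2^{-CL}\le\tau(E)\le2^{CL}.$$
The lower bound is witnessed by disjoint flat discs. For the upper bound, some $d+2$ data points span a simplex of $(d+1)$-volume at least $2^{-CL}$. On the other hand, for every $\tau<\tau(E)$, Lemma 5 places $E$ within $(\operatorname{diam}E)^2/\tau$ of an affine $d$-plane.

Run the test on $2^{-i}E$ for $|i|\le CL+1$, and take the largest accepted $i$. Then $c\,2^i\le\tau(E)\le2^{i+1}$. This proves Theorem 2(a). ∎

## 10. Encoding extension problems as point sets

Fix $2\le j<d$. Write $\mathbb R^n=\mathbb R^j\times\mathbb R^{n-j}$ and $Y=Gr(d-j,n-j)$. An *extension problem* consists of finite unions $D_0\subset D$ of faces of the unit grid in $\mathbb R^j$, together with a $\Lambda_0$-Lipschitz map $h:D_0\to Y$. Here $\Lambda_0\ge1$ is controlled, and $h$ can be evaluated to any fixed accuracy in polynomial time.

**Lemma 10.** *There are controlled constants $c_0,C$ such that, for each fixed $\Lambda\ge\Lambda_0$, an extension problem can be converted in polynomial time into a finite set $E\subset\mathbb Q^n$ with the following properties.*

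*(a) If $h$ has a $\Lambda_0$-Lipschitz extension $D\to Y$, then $\tau(E)\ge c_0$.*

*(b) If $\tau(E)>1/\Lambda$, then $h$ has a $C\Lambda$-Lipschitz extension $D\to Y$.*

*Proof.* We first fix a smoothing operation. Let $\rho$ be a small controlled constant, and let $W$ be the $\rho$-neighborhood of $D$ in $\mathbb R^j$. Take a partition of unity $\{\theta_i\}$ at scale $\rho$, as in Lemma 6. For each support meeting $W$, choose $u_i\in D$ within $2\rho$ of all its points. Choose $u_i\in D_0$ whenever the support meets $D_0$.

For a $\Lambda_0$-Lipschitz map $g:D\to Y$, let $\tilde g:W\to Y$ be the spectral retraction of $\sum\theta_i\,g(u_i)$. It has controlled $C^m$ norm. On $D_0$ the formula uses only values on $D_0$. So it also defines a map $\tilde h$ on $D_0$, with $\|\tilde h-h\|\le C\rho$ pointwise.

Let $\beta$ be the reciprocal of an integer, small compared with $\rho/\Lambda$, and let $t=\beta^m$. For each $u\in D\cap\beta\mathbb Z^j$, put into $E$ the cluster
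$$(u,0),\quad(u+te_1,0),\ \dots,\ (u+te_j,0).$$
If $u\in D_0$, add the points $(u,tw_1),\dots,(u,tw_{d-j})$. Here the $w_l$ are rational vectors within $t$ of an orthonormal basis of $\tilde h(u)$.

(a) Let $g$ be the extension, so that $\tilde g=\tilde h$ on $D_0$. For each grid point $u\in D_0$, use a bump function in $B(u,\beta/2)$ and (F1) to change $\tilde g(u)$ into $\operatorname{span}(w_l)$. The change has size $Ct$, so its $C^m$ norm is at most $Ct\beta^{-m}=C$. On $W\times B(0,1)$, set
$$\Pi(u,v)=0\oplus(1-\tilde g(u)),\qquad G(u,v)=(0,(1-\tilde g(u))v).$$
On $E$ we have $G=0$ and $\|DG-\Pi\|\le Ct$. Lemma 4 gives $\tau(E)\ge c_0$, with $c_0$ independent of $\Lambda$.

(b) By Lemma 5, rescaled, there is a $C\Lambda$-Lipschitz field of $d$-planes $P_u$ at the cluster centers. Each $P_u$ contains the directions of its cluster up to an error $C\Lambda t$. So $P_u$ is within $C\Lambda t$ of $\mathbb R^j\oplus y_u$ for some $y_u\in Y$, and we may take $y_u=\tilde h(u)$ when $u\in D_0$. As $t\le\beta$, the map $u\mapsto y_u$ is $C\Lambda$-Lipschitz.

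By (F2), extend it to a $C\Lambda$-Lipschitz field $y$ of symmetric matrices on $D$. This field stays within $C\Lambda\beta$ of $Y$, and on $D_0$ it is within $C(\Lambda\beta+\rho)$ of $h$. Extend $h-y$ from $D_0$ by (F2), add it to $y$, and apply (F1). The result is the required extension. ∎

## 11. Two hard extension problems

### 11.1. Maps into a Grassmannian of planes

**Lemma 11.** *Let $Y=Gr(2,k)$ with $3\le k\le n$. There is a controlled $\Lambda_0$ such that, for every fixed $\Lambda\ge\Lambda_0$, it is NP-hard to distinguish extension problems in $\mathbb R^3$ that have a $\Lambda_0$-Lipschitz extension from those that have no $\Lambda$-Lipschitz extension.*

*Proof.* We reduce from the following problem, which is NP-complete by Schaefer's theorem [18]. Given $M$ clauses, each listing four of the Boolean variables $1,\dots,V$, is there an assignment making exactly two entries of each clause true?

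*The domain.* Let $p$ be a large integer depending on $\Lambda$. To clause $i$ assign the cube $[10i,10i+6]\times[0,6]^2$, and assign its four entries to the four vertical faces. Let $D$ be the union of these cubes and the box $[0,10M+6]\times[-1,6]\times[-V,0]$. This set is contractible.

Trim each of the six faces of each cube by removing a border of width $1/p$. On the four vertical faces, use the horizontal positions
$$(10i,3),\quad(10i+2,0),\quad(10i+4,6),\quad(10i+6,3).$$
If the face at $(a,b)$ carries variable $v$, attach a wire running from $(a,b,1/p)$ to $(a,b,-v)$ and then to $(a,-1,-v)$. Join the wires of variable $v$ along the line $\mathbb R\times\{(-1,-v)\}$.

Let $D_0$ be the union of the trimmed faces and the wires. Its components are one set for each variable, together with the top and bottom faces. Distinct components are at least $1/p$ apart.

*The map.* Let $e=(0,0,1)$ and $J=\operatorname{diag}(-1,1,1)$. Fix a Lipschitz map $B:[-1,1]^2\to S^2$ of degree one that sends the boundary to $e$ and satisfies $B(-s,t)=JB(s,t)$. Tile $[-1,1]^2$ with $p^2$ rescaled copies of $B$. This gives a $Cp$-Lipschitz map $B_p$ of degree $p^2$ with the same symmetry.

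On each vertical face take centered orthonormal coordinates $(s,t)$, oriented by the outward normal. Let $\hat h=B_p$ on these central squares, and $\hat h=e$ elsewhere on $D_0$. Put $h=\hat h^\perp\in Gr(2,3)\subset Y$. The instance is the dilation of this configuration by the factor $p$.

*From an assignment to an extension.* We work before dilation. In each cube, pair the two true faces with the two false ones. Join paired central squares by disjoint tubes inside the cube, each a bi-Lipschitz image of $[-1,1]^2\times[0,1]$. Arrange that $(s,t)$ at the true end corresponds to $(-s,t)$ at the false end, which is consistent with orientations. Only six patterns occur, so the tubes can be fixed independently of $p$.

Let $g_0=B_p(s,t)$ in the tubes and $g_0=e$ elsewhere in $D$. Then $g_0=J\hat h$ on the components of false variables, and $g_0=\hat h$ on the others.

Let $\chi$ be a $p$-Lipschitz function into $[0,1]$ that equals $1$ on the former components and $0$ on the latter. Obtain $g$ by rotating $g_0$ through the angle $\pi\chi$ about the first axis. Rotation through $\pi$, composed with $J$, is $-1$. So $g=\pm\hat h$ on $D_0$, and $g^\perp$ extends $h$. This extension is $Cp$-Lipschitz, hence $\Lambda_0$-Lipschitz after dilation.

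*From an extension to an assignment.* We work after dilation. A $\Lambda$-Lipschitz extension lifts to a map $g$ into the Grassmannian of oriented $2$-planes, because $D$ is simply connected. Identify $S^2$ with the oriented planes in $\mathbb R^3$. On the component of variable $v$, we have $g=\epsilon_v\hat h$ for a sign $\epsilon_v$.

The tautological bundle restricts on $S^2$ to the tangent bundle. A multiple of its Euler form is therefore a closed $2$-form $\eta$ with $\int_{S^2}\eta=1$. By Stokes' theorem, $g^*\eta$ integrates to zero over the boundary of each cube.

A trimmed vertical face contributes $\epsilon_vp^2$, and the trimmed top and bottom contribute nothing. The borders have total area at most $Cp$. Hence, for each clause,
$$p^2\Big|\sum_{v\text{ in the clause}}\epsilon_v\Big|\le C\Lambda^2p.$$
If $p>C\Lambda^2$, every such sum is zero, and the signs give a satisfying assignment. ∎

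### 11.2. Maps into the circle

**Lemma 12.** *The conclusion of Lemma 11 also holds for $Y=Gr(1,2)\cong\mathbb R/\mathbb Z$.*

*Proof.* We use the hardness of Label Cover, which follows from the PCP theorem [2] and parallel repetition [17]. An instance is a bipartite graph with a map $\pi_{uv}:\mathcal A\to\mathcal A$ for each edge. A labeling $\ell$ satisfies that edge if $\pi_{uv}(\ell(u))=\ell(v)$. For each $\varepsilon>0$ there is a finite alphabet $\mathcal A$ for which it is NP-hard to distinguish instances where all edges can be satisfied from those where at most a fraction $\varepsilon$ can.

*An integer problem.* As in [1], introduce integer unknowns $z_{u,a}$, one for each vertex and label. The following sets of indices are called *hard*:
$$\{u\}\times\mathcal A,\qquad\{(u,a):\pi_{uv}(a)=b\}\cup\{(v,b'):b'\ne b\}.$$
The first is taken for every vertex $u$, and the second for every edge $uv$ and label $b$. The *soft* sets are all subsets of the sets $\{u\}\times\mathcal A$. A perfect labeling gives $z\in\{0,1\}$ with every hard sum equal to $1$ and every soft sum equal to $0$ or $1$.

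Conversely, suppose that the hard sums are $1$ and the soft sums are at most $T$ in absolute value. Then each vertex has between $1$ and $2T$ labels with $z\ne0$. Moreover
$$z_{v,b}=\sum_{\pi_{uv}(a)=b}z_{u,a}.$$
Choose one of these labels uniformly and independently at each vertex. Each edge is satisfied with probability at least $1/(2T)$.

*The extension problem.* Renumber the unknowns $z_1,\dots,z_p$, and list the hard and soft sets as $S_1,\dots,S_M$. Let $D$ be the box $[0,4p+2]\times[-3,2]\times[0,M+1]$ with the vertical shafts
$$\{|x_1-4l|<\tfrac12,\ |x_2|<\tfrac12\},\qquad 1\le l\le p,$$
removed. At height $i$, draw the boundary loop of the comb
$$\big([0,4p+2]\times[-3,-2]\big)\ \cup\ \bigcup_{l\in S_i}[4l-1,4l+1]\times[-2,1].$$
It encloses exactly the shafts indexed by $S_i$.

Dilate everything by $R=2p^2$, and mark one unit grid segment on each loop. Let $D_0$ be the union of the loops, with the interior of the marked segment removed from each soft loop. Let $h=0$ away from the marked segments. Along the marked segment of each hard loop, let $h$ wind once in the positive direction, at constant speed.

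Suppose $h$ has a $\Lambda$-Lipschitz extension, and let $z_l$ be its winding number around shaft $l$. Its degree along loop $i$ is $\sum_{l\in S_i}z_l$. This equals $1$ on a hard loop. On a soft loop all the winding takes place on a unit segment, so the sum is at most $C\Lambda$ in absolute value. Thus a fraction $c/\Lambda$ of the edges can be satisfied. We choose $\varepsilon<c/\Lambda$.

Now suppose $z$ comes from a perfect labeling. Let $\vartheta_l:D\to\mathbb R/\mathbb Z$ be the angle around shaft $l$, and put $g_0=\sum z_l\vartheta_l$. Its gradient is at most $Cp/R$, and each loop has length at most $CpR$.

On each component of $D_0$, the map $h-g_0$ has a real lift $\psi$, since that component is an arc or a loop on which the degree is zero. We may take $|\psi|\le Cp^2\le CR$. The lift is $C$-Lipschitz in arclength, and its values at the two ends of a removed segment differ by at most $1+Cp/R$.

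Two points of $D_0$ at distance less than $R$ lie on the same side or on adjacent sides of one loop. So $\psi$ is $C$-Lipschitz on $D_0$. Extend it by (F2). Then $g_0+\psi$ is a $\Lambda_0$-Lipschitz extension of $h$. ∎

*Proof of Theorem 2(b).* Choose $j$ as follows, and regard $\mathbb R^3$ as a subspace of $\mathbb R^j$.

| Case | $j$ | $Y$ | Hardness |
|---|---|---|---|
| $d\ge5$ | $d-2$ | $Gr(2,q+2)$ | Lemma 11 |
| $(d,n)=(4,6)$ | $3$ | $Gr(1,3)\cong Gr(2,3)$ | Lemma 11 |
| $(d,n)=(4,5)$ | $3$ | $Gr(1,2)$ | Lemma 12 |

By Lemma 10, for every large fixed $\Lambda$ it is NP-hard to distinguish $\tau(E)\ge c_0$ from $\tau(E)\le1/\Lambda$. The constant $c_0$ does not depend on $\Lambda$, so the gap is arbitrarily large. ∎

## 12. The finiteness principle

We use the following theorem of Fefferman [8]. There are controlled constants $k_0,C$ with this property. Let a finite set be given, with prescribed values $y(x)$ and tolerances $\epsilon(x)\ge0$. Suppose that on each subset of at most $k_0$ points some function with $\|f\|\le1$ satisfies $|f-y|\le\epsilon$. Then some function with $\|f\|\le C$ satisfies $|f-y|\le C\epsilon$ on the whole set.

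*Proof of Theorem 3.* Let $d\le2$ and $k^\#=n(k_0+1)$. By scaling, we may assume that $\tau(F)>1$ whenever $\#F\le k^\#$.

Fix $x\in E$. Let $F$ range over the subsets of $E$ that contain $x$ and have at most $k_0+1$ points. Let $\sigma_F$ be the closure of the set $\sigma(x)$ computed for $F$. We will use that the closure of a symmetric convex set in $\mathbb R^n$ lies in twice that set.

For $v\in\bigcap_F\sigma_F$, prescribe the value $0$ with tolerance $0$ on $E$. Prescribe also the value $tv_i$ with tolerance $t^2$ at $x+te_i$, for $1\le i\le n$. Fefferman's theorem gives $f\in I(E)$ with $\|f\|\le C$ and $|\nabla f(x)-v|\le Ct$. Letting $t\to0$, we get $\bigcap_F\sigma_F\subset C\sigma(x)$.

Next, there are $F_1,\dots,F_n$ with
$$\textstyle\bigcap_i\sigma_{F_i}\subset n\bigcap_F\sigma_F.$$
If the sets have interior, choose $n$ vectors of maximal absolute determinant in the union of their polars. By Cramer's rule, every vector in that union is a combination of these with coefficients in $[-1,1]$, which gives the inclusion. In general, enlarge each set by a ball of radius $\varepsilon$, and let $\varepsilon\to0$ along a sequence on which the chosen $F_i$ are constant.

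Apply Lemma 5 to $\bigcup_iF_i$. It follows that $C\sigma(x)$ contains the unit sphere of a $q$-plane. Sections 6–8 remain valid with any larger controlled value of $C_1$, so Lemma 7(a) and Section 8.1 give $\tau(E)\ge c$.

Now let $d\ge3$. Take $j=d-1$, so that $Y=\mathbb{RP}^q$. Let $D=[0,R]^2$ and $D_0=\partial D$. Let $h$ traverse a projective line once along a unit segment of $D_0$, and be constant elsewhere. This loop is not contractible. So the set $E$ from Lemma 10 has $\tau(E)\le1/\Lambda$.

Fix $k$, and take $R$ large in terms of $k$. Given $F\subset E$ with at most $k$ points, some open unit grid square away from $\partial D$ contains none of their cluster centers. Remove this square from $D$.

Identify the projective line with $\mathbb R/\mathbb Z$, and let $\vartheta$ be the angle about the center of the removed square. On $D_0$, the map $h-\vartheta$ has a $C$-Lipschitz real lift. By (F2), $h$ therefore has a $\Lambda_0$-Lipschitz extension to the smaller domain. Lemma 10(a), applied to that domain with the same clusters, gives $\tau(F)\ge c_0$. Since $k$ and $\Lambda$ are arbitrary, no finiteness principle holds. ∎

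## 13. Conclusion

Passing a manifold through an arbitrary set amounts to a linear Whitney problem followed by the selection of a field of normal planes. For curves and surfaces the selection meets no obstruction, and a finiteness principle holds. For $d=3$, and for $d=4$ with $n\ge7$, the obstruction is global but can be computed in polynomial time. In all other dimensions there is no analogue of the Fefferman–Klartag algorithm unless $\mathrm P=\mathrm{NP}$.

Theorems 2 and 3 allow the manifold to end away from the data. For manifolds required to be compact we have answered the qualitative question, in Theorem 1(b), but have not classified the complexity.

## Appendix A. Proof of Lemma 9

**A surface through the data.** Let $E_2$ be the set of data points within $2\delta$ of $K_2$. Every point of $K_2$ is within $2\delta$ of $E_2$. For $x\in E_2$, let $N_x$ be the span of the top two eigenvectors of $H_x$. The corresponding spectral gap is at least $\gamma/2$.

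By (H1) and Observation 1, the hypotheses of Lemma 6 hold for $E_2$ in dimension $2$, with $A$ independent of $\delta$. We obtain a surface $\mathcal S\supset E_2$ whose patches have a radius independent of $\delta$.

From now on, measure lengths in units of $\delta$. For small $\delta$, the following hold.

- Within distance $1000$ of each point of $E_2$, the surface is a graph of slope $o(1)$. There the nearest-point projection $\pi$ onto $\mathcal S$ is $C^1$, and its derivative is within $o(1)$ of the tangent projection.
- On these parts of $\mathcal S$, the bundle $V_2$ is transverse to $\mathcal S$, by the last assertion of Lemma 6. So an orientation of $V_2$ determines one of $\mathcal S$.
- By (2), the $900$-neighborhood of $E_2$ lies in $X'_2$, and the $800$-neighborhood of $K_1$ lies in $X'_1\cap X'_2$.

For nearby $y,y'\in\mathcal S$, call the image under $\pi$ of the segment $[y,y']$ an *arc*. In graph coordinates an arc has nearly constant direction, so any two nearby arcs are graphs over a common axis. If neither contains an endpoint of the other, their algebraic intersection number is therefore $0$ or $\pm1$.

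**From a cocycle to a flow.** Triangulate $\mathcal S$ by triangles of diameter less than $1$. No other bound on the triangulation is needed. Let $\mathcal S_2$ be the union of the triangles that come within $500$ of $E_2$, and $\mathcal S_1$ the union of those that come within $100$ of $K_1$.

The class of $\xi$ restricts to $(\mathcal S_2,\mathcal S_1)$. Represent it by a simplicial relative cocycle, and transfer its values to the dual edges. This gives a $1$-chain $f$. Its coefficients are ordinary real numbers, because the twisting agrees with the orientation system of $\mathcal S$.

The chain $f$ avoids the $100$-neighborhood of $K_1$, and $\partial f$ avoids the $500$-neighborhood of $E_2$. On relative cycles in the interior of $\mathcal S_2$, the class of $\xi$ is given by intersection with $f$.

**Rounding the flow.** Take a maximal $1$-separated subset of the part of $\mathcal S$ within $600$ of $E_2$. Join pairs at distance at most $4$ by arcs, forming a graph. Move each vertex of $f$ to a nearest vertex of this graph, and replace each dual edge by the corresponding arc, or by nothing if its ends coincide. Call the resulting flow $f'$.

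Each replacement takes place in a disc of diameter less than $20$. So $f-f'$ is the sum of a chain at distance more than $400$ from $E_2$ and the boundary of a $2$-chain at distance more than $50$ from $K_1$. In particular, $f'$ is conserved at the vertices within $300$ of $E_2$, and it vanishes within $50$ of $K_1$.

The incidence matrix of a directed graph is totally unimodular [19]. Hence there is an integer flow $f''$, conserved at the same vertices, with $\lfloor f'\rfloor\le f''\le\lceil f'\rceil$.

**Back to cocycles.** Send each vertex of $K_2$ to a generic point of $\mathcal S$ within distance $3$. Extend multilinearly and compose with $\pi$. The resulting map $\pi':K_2\to\mathcal S$ moves points by at most $8$. So, as a map of pairs into $(X'_2,\,X'_1\cap X'_2)$, it is homotopic to the inclusion of $(K_2,K_1)$. It sends edges to arcs. By genericity, these arcs avoid the vertices of the graph, and their endpoints avoid its arcs.

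Let $\xi'(e)$ and $\xi''(e)$ be the intersection numbers of $\pi'(e)$ with $f'$ and $f''$. Both are twisted cocycles on $(K_2,K_1)$, and $\xi''$ is integral. Each $\pi'(e)$ meets a controlled number of arcs of the graph, so $|\xi'-\xi''|\le C$.

The cocycles $\xi$ and $\xi'$ agree on all twisted relative cycles of $(K_2,K_1)$. Hence $\xi=\xi'+\partial^*u$ on $K_2$, for a real $0$-cochain $u$ that vanishes on $K_1$. Round $u$ to a nearest integer cochain $u''$. Then $\zeta=\xi''+\partial^*u''$ is an integer cocycle on $(K_2,K_1)$, and $|\xi-\zeta|\le C+1$. ∎
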